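\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\bP}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}

\title{Local uniqueness at polynomial scales\\ for Ising double random currents}
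\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $d\geq3$ and $\beta>\beta_c$, the double random current of the Ising model on $\Z^d$ has a locally unique macroscopic cluster as soon as the scale exceeds a fixed power of $1/(\beta-\beta_c)$. Such a power is necessary. The probability of failure is exponentially small, uniformly over boundary sources, over arbitrary bulk sources for one current and well separated bulk sources for the other, and over all couplings bounded below by $\beta$. This strengthens a recent theorem of Gunaratnam, Panagiotis, Panis and Severo. It also gives a quantitative form of Bodineau's theorem: the critical points of slabs converge to $\beta_c$ at a polynomial rate. The currents are never sprinkled. Instead, we combine the Aizenman--Kesten--Newman inequality with isoperimetry.
\end{abstract}

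\section{Introduction}

Throughout its ordered phase, the Ising model should resemble a model at very low temperature when observed beyond a suitable length. In dimensions $d\geq3$, this picture is made rigorous through percolation representations. Pisztora \cite{Pis96} constructed a coarse-graining of the random cluster (FK) model under an assumption of percolation in slabs. Bodineau \cite{Bod05} verified that assumption for all $\beta>\beta_c$, and Severo \cite{Sev} gave a shorter proof. Exponential decay of truncated correlations was then obtained by Duminil-Copin, Goswami and Raoufi \cite{DGR20}, and mixing of random currents by Hansen and Klausen \cite{HK}. Recently, Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} derived such results from \emph{supercritical sharpness} of the double random current. This says that for fixed $\beta>\beta_c$, whatever the sources on the boundary, the macroscopic cluster is locally unique with probability tending to one with the scale.

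These works do not say how large the scale must be when $\beta$ is close to $\beta_c$. Scaling theory predicts a power of $1/(\beta-\beta_c)$. The existing proofs use uniqueness statements for infinite-volume measures that come with no rate. Moreover, the gluing of two clusters in \cite{Sev,GPPS} has a cost exponential in the distance between them. For comparison, the bound of Duminil-Copin, Kozma and Tassion \cite{DKT} for Bernoulli percolation is $\exp(C|p-p_c|^{-2})$. In this paper we prove a power law for double random currents, and we allow sources in the bulk.

We fix $d\geq3$, and $c,C$ denote positive constants depending only on $d$. Distances and diameters refer to the $\ell^\infty$ norm $|\cdot|$. Let $\Lambda_n(x)=\{y\in\Z^d:|y-x|\leq n\}$ and $\Lambda_n=\Lambda_n(0)$. For $\Lambda\subset\Z^d$, let $E(\Lambda)$ be the set of nearest-neighbour edges with both endpoints in $\Lambda$, and let $\partial\Lambda$ be the set of vertices of $\Lambda$ with a neighbour outside.

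\paragraph{The Ising model.} Let $G=(V,E,J)$ be a finite multigraph with couplings $J_e\geq0$. We write $\langle\cdot\rangle_G$ for the expectation on $\{\pm1\}^V$ with weights $\exp(\sum_{xy\in E}J_{xy}\sigma_x\sigma_y)$, and $\sigma_A=\prod_{x\in A}\sigma_x$. For constant coupling $\beta$ on $\Z^d$, the plus state is $\langle\cdot\rangle^+_\beta$, its magnetisation is $m(\beta)$, and $\beta_c=\inf\{\beta:m(\beta)>0\}$. For $\beta>\beta_c$ we set
\[
\eps:=\min\{\beta-\beta_c,\,1/2\}.
\]

\paragraph{Random current representation.} A current on $G$ is a function $\n:E\to\{0,1,2,\dots\}$. Its weight is $\prod_eJ_e^{\n_e}/\n_e!$, and its sources are the vertices of odd $\n$-degree. Under $\bP^{A,B}_G$, two independent currents $\n_1,\n_2$ are sampled proportionally to their weights among currents with source sets $A$ and $B$. We always assume that $A$ and $B$ meet each component of $G$ in an even number of points. An edge is \emph{open} if $\n_1+\n_2$ is positive on it, and $\omega$ is the set of open edges. Given couplings $J$ on $\Z^d$, a finite set $\Lambda$ is identified with the weighted graph $(\Lambda,E(\Lambda),J)$.

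A \emph{crossing} of $\Lambda_m\setminus\Lambda_n$ is an open path in this annulus from $\partial\Lambda_{n+1}$ to $\partial\Lambda_m$. The local uniqueness event $U(L)$ of \cite{GPPS} is the event that $\Lambda_{8L}\setminus\Lambda_L$ has a crossing, and that all crossings of $\Lambda_{4L}\setminus\Lambda_{2L}$ are connected to each other in $\Lambda_{8L}\setminus\Lambda_L$. A subset $B$ of a box $\Lambda$ is \emph{$\ell$-separated} if distinct points of $B\setminus\partial\Lambda$ are at distance at least $\ell$. This puts no restriction on $B\cap\partial\Lambda$.

\begin{Thm}[Local uniqueness at polynomial scales]\label{thm:main}
Let $d\geq3$. There exists $\kappa=\kappa(d)<\infty$ such that the following holds. For every $\beta>\beta_c$, all couplings $J:E(\Z^d)\to[\beta,\infty)$, every $L\geq1$, every even set $A\subset\Lambda_{10L}$ and every even $\eps^{-\kappa}$-separated set $B\subset\Lambda_{10L}$,
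\[
\bP^{A,B}_{\Lambda_{10L}}[U(L)]\geq1-3\exp(-\eps^\kappa L).
\]
\end{Thm}

The main theorem of \cite{GPPS} concerns $J\equiv\beta$ and $A,B\subset\partial\Lambda_{10L}$, with no control of the dependence on $\beta$. Already in that case, the required scale is at least a power of $1/\eps$.

\begin{Prop}\label{prop:lower}
There exists $c>0$ such that, if $J\equiv\beta>\beta_c$ and $1\leq L\leq c\,\eps^{-1/d}$, then $\bP^{A,B}_{\Lambda_{10L}}[U(L)]\leq1-c$ for some $A,B\subset\partial\Lambda_{10L}$.
\end{Prop}

\begin{Rem}
Two questions remain open. First, our $\kappa$ is far larger than the predicted correlation length exponent. Second, we do not prove the theorem when \emph{both} source sets are arbitrary. The restriction on $B$ comes only from Lemma~\ref{lem:connect}. It could be removed if $\bP_G^{A,B}[x\lr y]\geq\langle\sigma_x\sigma_y\rangle_G^2$ held for all $A$ and $B$, which we could neither prove nor disprove.
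\end{Rem}

\paragraph{Consequences.} The FK-Ising measure $\phi^\xi_\Lambda$ with boundary condition $\xi$ is a mixture of the measures in Theorem~\ref{thm:main}, with random bulk sources $A$ (see Section~\ref{sec:FK}). The theorem therefore contains a quantitative version of Bodineau's. In both corollaries $J\equiv\beta$, and $\kappa$ is increased if necessary.

\begin{Coro}[Quantitative slab percolation]\label{cor:slab}
For all $\beta>\beta_c$, $L\geq1$ and $\xi$,
\[
\phi^\xi_{\Lambda_{10L}}[U(L)]\geq1-3\exp(-\eps^\kappa L).
\]
For $N$ large, the critical point $\beta_c(N)$ of the Ising model on $\Z^2\times\{-N,\dots,N\}^{d-2}$ satisfies
\[
0\leq\beta_c(N)-\beta_c\leq N^{-1/(2\kappa)}.
\]
\end{Coro}

Bulk sources also give decorrelation of sets that may be arbitrarily interlaced.

\begin{Coro}[Decorrelation of arbitrary sets]\label{cor:trunc}
For all $\beta>\beta_c$ and all disjoint, non-empty, finite $A,B\subset\Z^d$,
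\[
0\leq1-\frac{\langle\sigma_A\rangle^+_\beta\langle\sigma_B\rangle^+_\beta}{\langle\sigma_A\sigma_B\rangle^+_\beta}\leq3\sum_{b\in B}\exp\big(-\eps^\kappa\dist(b,A)\big).
\]
\end{Coro}

\paragraph{Description of the proof.} The strategy of \cite{Sev,GPPS}, which originates in \cite{BT17}, is to show that large clusters are dense and then to merge them by sprinkling. We instead count \emph{contacts}, which are closed edges between two large clusters. The argument of Aizenman, Kesten and Newman \cite{AKN87}, in the form given in \cite{GGR88,Cer15}, shows that a cluster with $v$ vertices accounts on average for at most about $v^{1/2}$ contacts. Hutchcroft \cite{Hut23} observed that this argument applies to percolation in a random environment. Pei \cite{Pei} recently applied it, together with Cerf's gluing lemma, to the critical FK-Ising model and to sourceless double currents. Our Lemmas~\ref{lem:glue} and~\ref{lem:AKN} are variants of those arguments.

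The new step is a lower bound on the number of contacts. By isoperimetry, a cluster that misses a macroscopic box has at least about $v^{1-1/d}$ of them. For $d\geq3$ the two bounds are incompatible, and an iteration over nested boxes shows that every long cluster spreads everywhere. Contacts also play a central role in \cite{DERST}, where they are combined with sprinkling.

The lower bound needs an input which ensures that the boundary of a cluster is approached by other large clusters. For the FK model, we obtain it directly with free boundary conditions. We do so by combining the surface tension argument of Lebowitz and Pfister \cite{LP81} with a version for sets of the differential inequality of Duminil-Copin and Tassion \cite{DT16}. For currents, the input is the result for the FK model, transferred by the switching lemma. The contact argument is thus used twice.

\begin{Rem}
We use no result of \cite{GPPS}, for the following reason. The sprinkling there is produced, for each current separately, by replacing a part $t$ of each coupling with a path of two edges of coupling $t'$, where $\tanh^2t'=\tanh t$. The switching lemma on the new graph counts this path as open also when its two halves are used by different currents. Given even parities, it is then open with probability $\tanh^4t'=\tanh^2t$, exactly like the edge it replaces. So it appears to us that no sprinkling is left for the sum of the currents, and that combining Propositions~3.1 and~3.2 of \cite{GPPS} requires a further argument. Theorem~\ref{thm:main} gives an independent proof of their theorem.
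\end{Rem}

\section{Preliminaries}

We refer to \cite{DC19,Gri06} for the standard facts below. We write $\langle\cdot\rangle_{\Lambda,t}$ when all couplings on $\Lambda$ are equal to $t$.

\subsection{Correlation inequalities}

Griffiths' inequalities state that $\langle\sigma_A\sigma_B\rangle_G\geq\langle\sigma_A\rangle_G\langle\sigma_B\rangle_G\geq0$. In particular, correlations increase when couplings are increased, edges are added or vertices are identified. By the GHS inequality \cite{GHS70}, in a field $h\mathsf h$ with $\mathsf h\geq0$, each $\langle\sigma_u\rangle$ is a concave function of $h\geq0$. If $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ have the same couplings and fields satisfying $|\mathsf h'|\leq\mathsf h$, then Lebowitz's inequality \cite{Leb77} gives
\begin{equation}\label{eq:Leb}
\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\sigma_v\rangle'\geq\big|\langle\sigma_u\rangle\langle\sigma_v\rangle'-\langle\sigma_u\rangle'\langle\sigma_v\rangle\big|.
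\end{equation}
Infinite fields, that is, frozen spins, are allowed by continuity. We also use the mean-field bound \cite{ABF87,DT16}
\begin{equation}\label{eq:MF}
m(t)^2\geq c(t-\beta_c)\qquad\text{for }\beta_c\leq t\leq\beta_c+1,
\end{equation}
and the following consequence of the Simon--Lieb inequality \cite{Sim80,Lie80}:
\begin{equation}\label{eq:SL}
\max_{u\in\partial\Lambda_k}\langle\sigma_0\sigma_u\rangle_{\Lambda_k,\beta_c}\geq ck^{1-d}\qquad\text{for }k\geq1.
\end{equation}
The next lemma is the Ising version of a lemma of Cerf \cite{Cer15}; see also \cite{Pei}.

\begin{Lem}\label{lem:critical}
If $r\geq2$ and $|x-y|\leq r$, then $\langle\sigma_x\sigma_y\rangle_{\Lambda_{2r}(x),\beta_c}\geq r^{-C}$.
\end{Lem}

\begin{proof}
By symmetry, the maximiser in \eqref{eq:SL} can be taken on any given face. Reflecting in that face and using Griffiths' inequality, the correlation between $0$ and $\pm2ke_i$ in $\Lambda_k\cup\Lambda_k(\pm2ke_i)$ is at least $ck^{2-2d}$. Now go from $x$ to $y$ by changing one coordinate at a time, with at most one extra edge per coordinate to fix the parity. Multiplying the bounds proves the claim.
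\end{proof}

\subsection{Switching lemma}

Let $\mathcal F_B$ be the event that every cluster contains an even number of points of $B$. The switching lemma \cite{GHS70,Aiz82} reads
\begin{equation}\label{eq:switch}
\bP_G^{A,\emptyset}[\mathcal F_B]=\frac{\langle\sigma_A\sigma_B\rangle_G\langle\sigma_B\rangle_G}{\langle\sigma_A\rangle_G}.
\end{equation}
For a set of vertices $\Gamma$, let $\Cl(\Gamma)$ be the event that $\Gamma$ is a cluster. Since weights factorise, given $\Cl(\Gamma)$ the currents on $G\setminus\Gamma$ have law $\bP_{G\setminus\Gamma}^{A\setminus\Gamma,B\setminus\Gamma}$. For the same reason,
\begin{equation}\label{eq:remove}
\bP_G^{A,B}[\Cl(\Gamma)]=\frac{\langle\sigma_B\rangle_{G\setminus\Gamma}}{\langle\sigma_B\rangle_G}\,\bP_G^{A,\emptyset}[\Cl(\Gamma)]\qquad\text{if }\Gamma\cap B=\emptyset.
\end{equation}
The ratio is at most one. This is the monotonicity in the sources used in \cite{DLQ,GPPS}.

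\begin{Lem}\label{lem:connect}
For all $A,B$ and all vertices $x,y$, we have $\bP_G^{A,B}[x\lr B\cup\{y\}]\geq\langle\sigma_x\sigma_y\rangle_G^2$.
\end{Lem}

\begin{proof}
Summing \eqref{eq:remove} over the sets $\Gamma\ni x$ which avoid $B\cup\{y\}$ bounds the probability of the complement by $\bP_G^{A,\emptyset}[x\nlr y]$. By \eqref{eq:switch} and Griffiths' inequality, $\bP_G^{A,\emptyset}[x\lr y]\geq\langle\sigma_x\sigma_y\rangle_G^2$.
\end{proof}

We need the following form of Lieb's inequality. The computation is that of \cite{DT16}, and the result also follows from \cite{DSS23}.

\begin{Lem}\label{lem:Lieb}
For distinct vertices $\fa,\fb$ of a graph $G$ without loops,
\[
\artanh\langle\sigma_\fa\sigma_\fb\rangle_G\leq\sum_{u\fb\in E}J_{u\fb}\langle\sigma_\fa\sigma_u\rangle_{G\setminus\{\fb\}}.
\]
\end{Lem}

\begin{proof}
Multiply the couplings at $\fb$ by $s\in[0,1]$ and set $g(s)=\langle\sigma_\fa\sigma_\fb\rangle$. By \eqref{eq:switch},
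\[
g'(s)=\sum_{u\fb\in E}J_{u\fb}\big(\langle\sigma_\fa\sigma_u\rangle-\langle\sigma_\fa\sigma_\fb\rangle\langle\sigma_u\sigma_\fb\rangle\big)=\sum_{u\fb\in E}J_{u\fb}\langle\sigma_\fa\sigma_u\rangle\,\bP^{\emptyset,\{\fa\}\Delta\{u\}}[\fa\nlr\fb].
\]
On the last event, the cluster of $\fb$ contains neither $\fa$ nor $u$. Summing \eqref{eq:remove} over this cluster, the term of index $u\fb$ is at most $J_{u\fb}\langle\sigma_\fa\sigma_u\rangle_{G\setminus\{\fb\}}\bP^{\emptyset,\emptyset}[\fa\nlr\fb]$. Since $\bP^{\emptyset,\emptyset}[\fa\nlr\fb]=1-g(s)^2$ and $g(0)=0$, the lemma follows by integration.
\end{proof}

Given the parities of both currents, the edges are independent. An edge on which both currents are even is open with probability $\tanh^2J_e$, and all other edges are open. Hence, when $J\geq\beta_c$, we may write
\begin{equation}\label{eq:bern}
\omega=\omega_0\cup\gamma,
\end{equation}
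where $\gamma$ is a Bernoulli percolation of parameter $p:=\tanh^2\beta_c$, independent of $\omega_0$.

\subsection{Random cluster model}\label{sec:FK}

The FK-Ising measure $\phi_G$ gives $\omega\subset E$ the weight $2^{k(\omega)}\prod_{e\in\omega}(e^{2J_e}-1)$, where $k(\omega)$ is the number of clusters. It is stochastically increasing in $J$, and $\phi_G[x\lr y]=\langle\sigma_x\sigma_y\rangle_G$. For a partition $\xi$ of $\partial\Lambda$, the measure $\phi_\Lambda^\xi$ is obtained by identifying the vertices in each class. It dominates the free measure $\phi_\Lambda$. Clusters and connections never use these identifications.

For every increasing event $\mathcal A$,
\begin{equation}\label{eq:Russo}
\partial_{J_e}\phi_G[\mathcal A]\geq\phi_G[e\text{ is closed and pivotal for }\mathcal A].
\end{equation}
Indeed, with $p_e=1-e^{-2J_e}$, the derivative equals
\[
\tfrac2{p_e}\,\phi_G[e\text{ open}]\,\phi_G[e\text{ closed}]\,\big(\phi_G[\mathcal A\mid e\text{ open}]-\phi_G[\mathcal A\mid e\text{ closed}]\big).
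\]
We have $\phi_G[e\text{ open}]\geq p_e/2$. Conditioning $e$ to be open rather than closed increases the law of the other edges, so the bracket is at least $\phi_G[e\text{ pivotal}\mid e\text{ closed}]$.

For a box $\Lambda$, consider the two classes of measures
\[
\cM^{\rm FK}(\Lambda)=\{\phi_\Lambda^\xi\},\qquad\cM^{\rm RC}(\Lambda)=\{\bP_\Lambda^{A,B}:A\subset\Lambda,\ B\subset\partial\Lambda\},
\]
where the couplings range over all $J\geq\beta$. Each class has the \emph{Markov property}: given the state of the edges outside a smaller box $\Lambda'$, the law on $E(\Lambda')$ is in the same class for $\Lambda'$.

Every measure in $\cM^{\rm FK}(\Lambda)$ is a mixture of measures in $\cM^{\rm RC}(\Lambda)$. Indeed, by \cite{LW16}, $\phi^\xi_\Lambda$ is the law of the support of $\n_1+\n_2$, where $\n_1$ has independent Poisson$(J_e)$ entries and $\n_2$ is an independent sourceless current on the graph with the identifications $\xi$. Seen on $\Lambda$, the current $\n_2$ has its sources in $\partial\Lambda$. It remains to condition on the sources of $\n_1$ and $\n_2$.

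\section{Proof of Theorem~\ref{thm:main}}

We deduce the theorem from four propositions, proved in Sections~\ref{sec:dense}--\ref{sec:unique}. Since $\eps\leq1/2$, any constant depending only on $d$ is at most $\eps^{-C}$. The first proposition is the only place where the distance to $\beta_c$ enters.

\begin{Prop}[Density]\label{prop:dense}
There exists $C$ such that for every $K\geq\eps^{-C}$, every box $\Lambda$, every $z$ with $\Lambda_K(z)\subset\Lambda\setminus\partial\Lambda$ and every $\PP\in\cM^{\rm FK}(\Lambda)$,
\[
\PP[\Lambda_K(z)\lr\partial\Lambda]\geq1-\exp(-K^{1/4}).
\]
\end{Prop}

Let $\cS(n)$ be the \emph{spreading} event that every cluster of $\omega\cap E(\Lambda_{10n})$ which meets both $\Lambda_n$ and $\partial\Lambda_{10n}$ meets each of the $2d$ boxes $\Lambda_n(\pm ne_i)$. The second proposition gives a criterion for this event.

Let $K=\lfloor n^\alpha\rfloor$, where $\alpha\in(0,1/12]$ is fixed in Proposition~\ref{prop:spread}. Let $\Lambda=\Lambda_{10n}$, let $T$ be one of the boxes $\Lambda_n(\pm ne_i)$, and set $X=\partial\Lambda\cup T$. The points of $K\Z^d\cap\Lambda_{5n}$ are called \emph{sites}, and two sites are neighbours if they differ by some $\pm Ke_j$. The \emph{core} consists of the sites $z$ with $\Lambda_{10K}(z)\subset T$. Given $\Gamma\subset\Lambda\setminus T$, a site $z$ is \emph{vacant} if $\Lambda_{10K}(z)\cap\Gamma=\emptyset$, and \emph{exposed} if a path of vacant sites joins it to the core.

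We say that $\PP$ satisfies $\mathrm H(n)$ if there is an event $\mathcal E$ with $\PP[\mathcal E]\geq1-\exp(-K^{1/5})$ such that, for every choice of $T$, every $\Gamma\subset\Lambda\setminus T$ and every exposed site $z$,
\begin{equation}\label{eq:H}
\sum_{y\in\Lambda_K(z)}\PP[\Cl(\Gamma),\,y\lr X]\geq K^{-5d}\,\PP[\Cl(\Gamma)\cap\mathcal E].
\end{equation}

\begin{Prop}[Spreading]\label{prop:spread}
There exist $\alpha$ and $n_0$, depending only on $d$, such that the following holds for $n\geq n_0$. If $\PP\in\cM^{\rm FK}(\Lambda_{10n})\cup\cM^{\rm RC}(\Lambda_{10n})$ satisfies $\mathrm H(n)$, then
\begin{equation}\label{eq:spread}
\PP[\cS(n)]\geq1-\exp(-n^{\alpha/6}).
\end{equation}
\end{Prop}

A vertex $y$ is \emph{$s$-long} if $y\lr\partial\Lambda_s(y)$. Let $\cG_x(s)$ be the event that $\Lambda_s(x)$ contains an $s$-long vertex, and that all $s$-long vertices of $\Lambda_{5s}(x)$ are connected in $\Lambda_{10s}(x)$. We write $\cG(s)=\cG_0(s)$. These events can be chained: if $\cG_x(s)$ and $\cG_{x'}(s)$ hold with $|x-x'|\leq s$, then the $s$-long vertices of $\Lambda_{5s}(x)\cup\Lambda_{5s}(x')$ are connected in $\Lambda_{10s}(x)\cup\Lambda_{10s}(x')$. Below, $\cM$ is either of the two classes.

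\begin{Prop}[Uniqueness]\label{prop:unique}
There exist integers $q$ and $n_1$, depending only on $d$, such that the following holds for $n\geq n_1$ and $s=n^q$. If \eqref{eq:spread} holds for all $\PP\in\cM(\Lambda_{10n})$, then $\PP[\cG(s)]\geq1-1/n$ for all $\PP\in\cM(\Lambda_{10s})$.
\end{Prop}

\begin{Prop}[Renormalisation]\label{prop:renorm}
There exist $\eta,c>0$ and $M<\infty$, depending only on $d$, such that the following holds. If $\PP[\cG(s)]\geq1-\eta$ for all $\PP\in\cM(\Lambda_{10s})$, then
\[
\PP[\cG(L)]\geq1-\exp(-cL/s)
\]
for all $L\geq Ms$ and $\PP\in\cM(\Lambda_{10L})$. When $\cM=\cM^{\rm RC}$, this also holds for $\PP=\bP^{A,B}_{\Lambda_{10L}}$ with $A$ arbitrary and $B$ any $Ms$-separated set.
\end{Prop}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
\textbf{Step 1: the FK model.} Take $n=\lceil\eps^{-C}\rceil$ with $C$ large, so that Proposition~\ref{prop:dense} applies to $K=\lfloor n^\alpha\rfloor$. Let $\mathcal E$ be the event that $\Lambda_K(z)\lr\partial\Lambda$ for every site $z$. By a union bound, $\PP[\mathcal E]\geq1-\exp(-K^{1/5})$ for every $\PP\in\cM^{\rm FK}(\Lambda)$, and \eqref{eq:H} is immediate. Propositions~\ref{prop:spread}--\ref{prop:renorm} then give $s_1\leq\eps^{-C}$ such that
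\begin{equation}\label{eq:FKdone}
\phi^\xi_{\Lambda_{10L}}[\cG(L)]\geq1-\exp(-cL/s_1)\qquad\text{for all $L\geq Ms_1$ and all }\xi.
\end{equation}

\textbf{Step 2: currents.} Take a new $n=\lceil\eps^{-C}\rceil$, with $C$ so large that $K\geq(Ms_1)^2$. We check that every $\bP_\Lambda^{A,B}\in\cM^{\rm RC}(\Lambda)$ satisfies $\mathrm H(n)$, with $\mathcal E$ the sure event.

Fix $\Gamma$ and a path of vacant sites from $z$ to a core site $z'$, and let $D=\Lambda\setminus\Gamma$. For each site $w$ of the path, $\Lambda_{10K}(w)\subset D$. By \eqref{eq:FKdone} and the Markov property, the $\phi_D$-probability that some $\cG_w(K)$ fails is at most $Cn^d\exp(-c\sqrt K)\leq1/2$. By chaining, $\phi_D[\Lambda_K(z)\lr\Lambda_K(z')]\geq1/2$. Thus there are $y\in\Lambda_K(z)$ and $y'\in T$ with
\[
\langle\sigma_y\sigma_{y'}\rangle_D\geq\tfrac12(2K+1)^{-2d}.
\]
Given $\Cl(\Gamma)$, the currents on $D$ have law $\bP_D^{A\setminus\Gamma,B\setminus\Gamma}$. Since $B\cup\{y'\}\subset X$, Lemma~\ref{lem:connect} shows that $y\lr X$ with conditional probability at least $\frac14(2K+1)^{-4d}\geq K^{-5d}$. This is \eqref{eq:H}.

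Propositions~\ref{prop:spread}--\ref{prop:renorm} now give $\kappa_0=\kappa_0(d)$ such that
\begin{equation}\label{eq:RCdone}
\bP^{A,B}_{\Lambda_{10L}}[\cG(L)]\geq1-\exp(-\eps^{\kappa_0}L)
\end{equation}
for all $L\geq\eps^{-\kappa_0}$, all $A$ and all $\eps^{-\kappa_0}$-separated $B$.

\textbf{Step 3: from $\cG$ to $U$.} The theorem is trivial for $L\leq\eps^{-\kappa}$, so assume $L>\eps^{-\kappa}$ and let $L'=\lfloor L/20\rfloor$. Conditioning on the currents outside a smaller box changes the sources only on its boundary. Hence, by \eqref{eq:RCdone}, the events $\cG_x(L')$ for $x\in L'\Z^d\cap\Lambda_{9L}$ all hold with probability at least $1-C\exp(-\eps^{\kappa_0}L')$. This is at least $1-\exp(-\eps^\kappa L)$ if $\kappa$ is large enough.

Suppose that they all hold. Chaining along an axis gives a crossing of $\Lambda_{8L}\setminus\Lambda_L$. Each crossing of $\Lambda_{4L}\setminus\Lambda_{2L}$ contains an $L'$-long vertex of $\partial\Lambda_{3L}$. Chaining over the points $x$ within distance $L'$ of $\partial\Lambda_{3L}$ connects all these vertices inside $\Lambda_{8L}\setminus\Lambda_L$. So $U(L)$ occurs.
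\end{proof}

\section{Proof of the density estimate}\label{sec:dense}

For finite sets $Y\subset S\subset\Z^d$, let $\langle\cdot\rangle^Y_{S,t}$ be the Ising measure on $S$ with coupling $t$ and free boundary conditions, with the spins of $Y$ frozen to $+1$. Let $\Delta S$ be the set of pairs $(u,v)$ of neighbours with $u\in S$ and $v\notin S$.

\begin{Lem}\label{lem:phi}
If $Y$ is connected and has diameter at least $k$, then for $\beta_c\leq t\leq\beta_c+1$,
\[
\sum_{(u,v)\in\Delta S}\langle\sigma_u\rangle^Y_{S,t}\geq c(t-\beta_c)^2k.
\]
\end{Lem}

\begin{proof}
Contract $Y$ to a vertex $\fa$ and $\Z^d\setminus S$ to a vertex $\fb$, and remove the loops. Let $\langle\cdot\rangle^{\pm}$ and $Z^\pm$ be the expectation and the partition function with $\sigma_\fa=1$ and $\sigma_\fb=\pm1$. Set
\[
F(t):=\artanh\langle\sigma_\fa\sigma_\fb\rangle=\tfrac12\log(Z^+/Z^-),\qquad\rho_u:=\langle\sigma_u\rangle^-/\langle\sigma_u\rangle^+.
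\]
Then $\rho_\fa=1$, $\rho_\fb=-1$, and $\langle\sigma_u\rangle^+\geq m(t)$ for all $u$. By \eqref{eq:Leb},
\[
F'(t)=\frac12\sum_{uv}\big(\langle\sigma_u\sigma_v\rangle^+-\langle\sigma_u\sigma_v\rangle^-\big)\geq\frac{m(t)^2}2\sum_{uv}|\rho_u-\rho_v|.
\]
Some coordinate takes at least $k$ values on $Y$. Hence $Y$ meets $k$ distinct lines parallel to another axis, and these contain $k$ edge-disjoint paths from $\fa$ to $\fb$. Each path contributes at least $2$ to the last sum, so $F'(t)\geq km(t)^2$. By \eqref{eq:MF} and $F(\beta_c)\geq0$, we get $F(t)\geq c(t-\beta_c)^2k$. Lemma~\ref{lem:Lieb} bounds $F(t)$ by $t$ times the sum in the statement.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:dense}}]
By monotonicity, we may assume free boundary conditions and $J\equiv\beta_c+\eps$. Replace each edge by two parallel edges: a \emph{primary} one of coupling $\beta_c$ and a \emph{secondary} one of coupling $\eps$. This does not change the law of the connections.

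Let $k=\lfloor\sqrt K\rfloor$ and choose at least $cK^{d/2}$ disjoint boxes $\Lambda_k(y)$ in $\Lambda_K(z)$. Call $y$ a \emph{seed} if it is connected to $\partial\Lambda_k(y)$ by primary edges of $\Lambda_k(y)$. By \eqref{eq:SL}, this has probability at least $ck^{1-d}$ given the edges outside $\Lambda_k(y)$. So there is no seed with probability at most $\exp(-c\sqrt K)$. By a union bound, it suffices to show that for each $y$,
\begin{equation}\label{eq:seed}
\PP[y\text{ is a seed},\ y\nlr\partial\Lambda]\leq\exp(-c\eps^4k).
\end{equation}

Reveal the cluster $Y$ of $y$ for the primary edges of $\Lambda_k(y)$, and suppose that $y$ is a seed. For $t>\beta_c$, let $\psi_t$ be the FK measure on $\Lambda$ with $Y$ contracted to a vertex, coupling $t-\beta_c$ on the edges at $Y$, and coupling $t$ elsewhere. No secondary edge has been revealed, so the conditional law of the configuration dominates $\psi_{\beta_c+\eps}$. Set $f(t)=\psi_t[Y\nlr\partial\Lambda]$.

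Let $\mathsf S$ be the set of vertices not connected to $\partial\Lambda$. Given $\mathsf S=S\supset Y$, the configuration in $S$ is a free FK measure. An edge $(u,v)\in\Delta S$ is closed, and it is pivotal for $\{Y\lr\partial\Lambda\}$ when $u\lr Y$ in $S$. The conditional probability of this connection is the magnetisation at $u$ with $Y$ frozen to $+1$ and the edges at $Y$ weakened from $t$ to $t-\beta_c$. By the GHS inequality, it is at least $\frac{t-\beta_c}t\langle\sigma_u\rangle^Y_{S,t}$. Thus \eqref{eq:Russo} and Lemma~\ref{lem:phi} give, for $\beta_c<t\leq\beta_c+\eps$,
\[
-f'(t)\geq\sum_{S\supset Y}\psi_t[\mathsf S=S]\,\frac{t-\beta_c}t\sum_{(u,v)\in\Delta S}\langle\sigma_u\rangle^Y_{S,t}\geq c(t-\beta_c)^3k\,f(t).
\]
Integrating from $\beta_c+\eps/2$ to $\beta_c+\eps$ proves \eqref{eq:seed}.
\end{proof}

\section{Proof of the spreading property}\label{sec:spread}

In the next two lemmas, $\Lambda$ is a box, $\PP$ is a mixture of measures in $\cM^{\rm RC}(\Lambda)$, and $\partial\Lambda\subset X\subset\Lambda$. Both inequalities are linear in $\PP$, so in the proofs we may assume $\PP=\bP_\Lambda^{A,B}$ with $B\subset\partial\Lambda$.

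\begin{Lem}[Gluing]\label{lem:glue}
Let $r\geq2$, $\Gamma\subset\Lambda$, $x\in\Gamma$ and $y\in\Lambda_r(x)\setminus\Gamma$. If $Q:=\Lambda_{2r}(x)\subset\Lambda$, then
\[
\PP[\Cl(\Gamma),\,y\lr X]\leq r^C\sum_{\substack{uv\in E(Q)\\u\in\Gamma,\ v\notin\Gamma}}\PP[\Cl(\Gamma),\,v\lr X].
\]
\end{Lem}

\begin{proof}
Let $\mathbb Q=\bP_{\Lambda\setminus\Gamma}^{A\setminus\Gamma,B\setminus\Gamma}$ be the conditional law given $\Cl(\Gamma)$. Let $V$ be the set of vertices of $Q\setminus\Gamma$ with a neighbour in $\Gamma\cap Q$. Condition further on the cluster $\Gamma'$ of $y$, and suppose that it meets $X$. We claim that, with conditional probability at least $r^{-C}$, some $v\in V$ is connected to $X$ after opening at most one edge of $E(Q\setminus\Gamma)$.

This is clear if $\Gamma'$ meets $V$. Otherwise, give $Q$ the coupling $\beta_c$, and contract $\Gamma\cap Q$ to $\fa$ and $\Gamma'\cap Q$ to $\fb$. No edge joins $\fa$ to $\fb$. Lemma~\ref{lem:critical} and two applications of Lemma~\ref{lem:Lieb} give
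\[
r^{-C}\leq\langle\sigma_\fa\sigma_\fb\rangle\leq\beta_c^2\sum_{v\fa}\sum_{w\fb}\langle\sigma_v\sigma_w\rangle_{Q\setminus(\Gamma\cup\Gamma'),\beta_c},
\]
where the sums run over the edges at $\fa$ and at $\fb$. So there are $v\in V$ and a neighbour $w$ of $\Gamma'\cap Q$ with $\langle\sigma_v\sigma_w\rangle_{\Lambda\setminus(\Gamma\cup\Gamma')}\geq r^{-C}$. Apply Lemma~\ref{lem:connect} in $\Lambda\setminus(\Gamma\cup\Gamma')$. With conditional probability at least $r^{-C}$, the vertex $v$ is connected to $B\subset X$ or to $w$. In the second case, opening the edge from $w$ to $\Gamma'$ connects $v$ to $X$. This proves the claim.

By \eqref{eq:bern}, $\mathbb Q[v\lr X\text{ in }\omega\cup\{e\}]\leq p^{-1}\mathbb Q[v\lr X]$ for every edge $e$. A union bound over $v$ and $e$ now gives $\mathbb Q[y\lr X]\leq r^C\sum_{v\in V}\mathbb Q[v\lr X]$.
\end{proof}

Fix a possibly empty set $T\subset X$. A cluster is \emph{exceptional} if it meets $X$ but not $T$. A \emph{contact} is an edge with one endpoint in an exceptional cluster and the other in a different cluster which meets $X$. For $Q\subset\Lambda$, let $\cN_Q$ be the number of contacts in $E(Q)$. We write $\sum^*_\Gamma$ for a sum over exceptional clusters. It is important that clusters meeting $T$ do not contribute to the next bound.

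\begin{Lem}[Counting contacts]\label{lem:AKN}
For every $Q\subset\Lambda$ and $\lambda\geq1$,
\[
\EE[\cN_Q]\leq C\sqrt\lambda\;\EE\Big[\sum\nolimits^*_\Gamma|\Gamma\cap Q|^{1/2}\Big]+C|\Lambda|^3e^{-\lambda}.
\]
\end{Lem}

\begin{proof}
Write $\omega=\omega_0\cup\gamma$ as in \eqref{eq:bern}. Let $N_e$ be the number of exceptional clusters containing an endpoint of $e$, and let $N_e^i$ be its value when $\gamma_e$ is set to $i$. Merging two clusters never increases the number of exceptional ones, and it strictly decreases this number when the merging edge is a contact. Since contacts are closed,
\[
\EE[(p-\gamma_e)N_e]=p(1-p)\,\EE[N_e^0-N_e^1]\geq p\,\PP[e\text{ is a contact}].
\]
Summing over $e\in E(Q)$ gives
\[
p\,\EE[\cN_Q]\leq\EE\Big[\sum\nolimits^*_\Gamma h(\Gamma)\Big],\qquad\text{where }h(\Gamma):=\sum_{e\in E(Q):\,e\cap\Gamma\neq\emptyset}(p-\gamma_e).
\]
Given $\omega_0$, explore the cluster $\Gamma$ of a fixed vertex, revealing $\gamma_e$ for every edge that touches it. The values revealed in $E(Q)$ form an initial segment of an i.i.d.\ Bernoulli$(p)$ sequence, of length at most $2d|\Gamma\cap Q|$. Apply Hoeffding's inequality with a union bound over the vertex and the length. Outside an event of probability $C|\Lambda|^2e^{-2\lambda}$, all clusters satisfy $h(\Gamma)\leq(2d\lambda|\Gamma\cap Q|)^{1/2}$. On that event we use the trivial bound $\sum^*_\Gamma h(\Gamma)\leq2|E(Q)|$.
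\end{proof}

We also use the isoperimetric inequality in a discrete cube $\mathcal Q$ (see \cite{BL91}). For $W\subset\mathcal Q$, at least $c\min\{|W|,|\mathcal Q\setminus W|\}^{1-1/d}$ points of $W$ have a neighbour in $\mathcal Q\setminus W$.

\begin{proof}[Proof of Proposition~\textup{\ref{prop:spread}}]
Fix $T=\Lambda_n(\pm ne_i)$ and $X=\partial\Lambda\cup T$. We must show that exceptional clusters are unlikely to meet $\Lambda_n$. The constants $c,C$ below do not depend on $\alpha\in(0,1/12]$.

For $0\leq j\leq K$, set
\[
r_j=K\big(\lfloor5n/K\rfloor-j\lfloor n/K^2\rfloor\big),\qquad Q_j=\Lambda_{r_j},\qquad Q_j^+=\Lambda_{r_j+35K}.
\]
For $n$ large, $\Lambda_{3n}\subset Q_j\subset\Lambda_{5n}$. Let $v_j(\Gamma)$ be the number of sites of $Q_j$ which are not vacant for $\Gamma$, and set
\[
P_j:=\EE\Big[\sum\nolimits^*_\Gamma v_j(\Gamma)^{1-1/d}\Big].
\]
The sum inside the expectation is always at most $|\Lambda|^2$.

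\textbf{Step 1: there are many contacts.} Fix a set $\Gamma$ which meets $X$ but not $T$. The core is vacant, connected, and has at least $c(n/K)^d$ sites. Let $W$ be its component among the vacant sites of $Q_j$. Both $W$ and its complement in the sites of $Q_j$ have size at least $cv_j(\Gamma)$. By isoperimetry, at least $cv_j(\Gamma)^{1-1/d}$ sites $z\in W$ have a non-vacant neighbour.

Such a site $z$ is exposed, and there is $x\in\Gamma$ with $|x-z|\leq11K$. Combining \eqref{eq:H} with Lemma~\ref{lem:glue} for $r=12K$ gives
\[
\PP[\Cl(\Gamma)\cap\mathcal E]\leq K^C\sum_{\substack{uv\in E(\Lambda_{35K}(z))\\u\in\Gamma,\ v\notin\Gamma}}\PP[\Cl(\Gamma),\,v\lr X].
\]
On the event appearing on the right, $uv$ is a contact. Sum over $z$ and then over $\Gamma$. Each contact is counted for at most two clusters and a bounded number of sites, so
\begin{equation}\label{eq:many}
P_j\leq K^C\,\EE[\cN_{Q_j^+}]+|\Lambda|^2\exp(-K^{1/5}).
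\end{equation}

\textbf{Step 2: there are few contacts.} Let $j\geq1$, and let $\Gamma$ be an exceptional cluster meeting $Q_j^+$. It also meets $\partial\Lambda$, so it joins $Q_j^+$ to $\partial Q_{j-1}$. These sets are at distance at least $cn/K$, whence $v_{j-1}(\Gamma)\geq cn/K^2$. Moreover, $|\Gamma\cap Q_j^+|\leq CK^dv_{j-1}(\Gamma)$. As $d\geq3$, we have $1-\frac1d\geq\frac12+\frac16$, and therefore
\[
|\Gamma\cap Q_j^+|^{1/2}\leq K^Cn^{-1/6}\,v_{j-1}(\Gamma)^{1-1/d}.
\]
Lemma~\ref{lem:AKN} with $\lambda=K$ yields
\begin{equation}\label{eq:few}
\EE[\cN_{Q_j^+}]\leq K^Cn^{-1/6}P_{j-1}+C|\Lambda|^3e^{-K}.
\end{equation}

\textbf{Step 3: iteration.} By \eqref{eq:many} and \eqref{eq:few}, there is $C_1=C_1(d)\geq1$ such that
\[
P_j\leq K^{C_1}n^{-1/6}P_{j-1}+n^{C_1}\exp(-K^{1/5}).
\]
Fix $\alpha=1/(12C_1)$. For $n$ large, the coefficient of $P_{j-1}$ is at most $1/2$, so
\[
P_K\leq2^{-K}|\Lambda|^2+2n^{C_1}\exp(-K^{1/5})\leq\tfrac1{2d}\exp(-n^{\alpha/6}).
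\]
An exceptional cluster meeting $\Lambda_n$ has $v_K(\Gamma)\geq1$, so such a cluster exists with probability at most $P_K$. A union bound over the $2d$ choices of $T$ concludes the proof.
\end{proof}

\section{Proof of uniqueness and renormalisation}\label{sec:unique}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:unique}}]
Let $\Lambda=\Lambda_{10s}$ with $s=n^q$ and $q\geq4$. The constants $c,C$ below do not depend on $q$, and $n$ is large in terms of $q$. Let $\mathcal D$ be the event that the translate of $\cS(n)$ by $z$ holds for every $z\in n\Z^d\cap\Lambda_{9s}$. By the Markov property, $\PP[\mathcal D^c]\leq Cs^d\exp(-n^{\alpha/6})$.

Call a cluster \emph{large} if it meets $\Lambda_{9s}$ and has diameter greater than $20n$. If a large cluster meets $\Lambda_n(z)$, then it joins this box to $\partial\Lambda_{10n}(z)$. On $\mathcal D$, it therefore meets the boxes $\Lambda_n(z\pm ne_i)$. By induction,
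\begin{equation}\label{eq:everywhere}
\text{on $\mathcal D$, every large cluster meets $\Lambda_n(z)$ for all }z\in n\Z^d\cap\Lambda_{9s}.
\end{equation}
In particular, $\cG(s)$ occurs if $\mathcal D$ does and there is exactly one large cluster.

\textbf{Existence.} The box $\Lambda_{9s}$ contains at least $c(s/n)^d$ disjoint boxes $\Lambda_{21n}(z)$. By Lemma~\ref{lem:connect} and \eqref{eq:SL}, given the edges outside such a box, its centre is connected to its boundary with probability at least $cn^{2-2d}$. So there is no large cluster with probability at most $\exp(-cs^dn^{2-3d})\leq e^{-n}$.

\textbf{Uniqueness.} We use the lemmas of Section~\ref{sec:spread} with $X=\partial\Lambda\cup\Lambda_n$ and $T=\emptyset$. Let $Q=\Lambda_{6s}$. By \eqref{eq:everywhere}, on $\mathcal D$ every exceptional cluster meeting $Q$ meets $\Lambda_n$, so there are at most $|\Lambda_n|$ such clusters. Lemma~\ref{lem:AKN} with $\lambda=n$ gives
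\[
\EE[\cN_Q]\leq n^Cs^{d/2}.
\]
Let $\mathcal T$ be the event that $\mathcal D$ occurs and there are two large clusters. Fix $z\in n\Z^d\cap\Lambda_{5s}$. On $\mathcal T$, there are $x,y\in\Lambda_n(z)$ lying in distinct clusters which both meet $X$. Sum Lemma~\ref{lem:glue}, with $r=2n$, over $x$, $y$ and the cluster of $x$. This gives $\PP[\mathcal T]\leq n^C\,\EE[\cN_{\Lambda_{5n}(z)}]$. Summing over $z$,
\[
(s/n)^d\,\PP[\mathcal T]\leq n^C\,\EE[\cN_Q].
\]
Hence $\PP[\mathcal T]\leq n^Cs^{-d/2}$, which is at most $n^{-2}$ if $q$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:renorm}}]
This is a standard Peierls argument. Here \emph{sites} are the points of $s\Z^d$, and two sites at distance $s$ are \emph{$*$-adjacent}. A site $x\in\Lambda_{9L}$ is \emph{bad} if $\cG_x(s)$ fails, and all other sites are \emph{good}. A site $x\in\Lambda_{9L}$ is \emph{spoiled} if $\Lambda_{10s}(x)$ meets $B$. For the FK model, no site is spoiled.

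Let $\ell=\lfloor L/(10s)\rfloor$ and consider a self-avoiding $*$-path of $\ell$ sites in $\Lambda_{9L}$. Each point of $B$ spoils at most $21^d$ sites, and sites spoiled by distinct points are at least $M-20$ steps apart. So for $M$ large, at most half of the sites of the path are spoiled. Among the others we can choose $c\ell$ sites whose boxes $\Lambda_{10s}(x)$ are disjoint. By the Markov property, they are all bad with probability at most $\eta^{c\ell}$. Thus a path of $\ell$ bad sites exists with probability at most
\[
C(L/s)^d\,3^{d\ell}\eta^{c\ell}\leq\exp(-cL/s),
\]
provided $\eta$ is small and $M$ is large.

Suppose there is no such path, and let $\mathcal O$ be the infinite nearest-neighbour component of good sites. We use the connectivity of boundaries in $\Z^d$ \cite{DP96,Tim13}. Each $*$-component of the complement of $\mathcal O$ has a $*$-connected inner boundary made of bad sites, so its diameter is at most $L/10$. Its outer $*$-boundary is connected and lies in $\mathcal O$. Consequently, every $*$-connected set of sites of diameter greater than $L/10$ meets $\mathcal O$, and any two sites of $\mathcal O\cap\Lambda_{7L}$ are joined in $\mathcal O\cap\Lambda_{8L}$.

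An $L$-long vertex of $\Lambda_{5L}$ starts an open path of diameter $L$ or more in $\Lambda_{6L}$. This path passes within distance $s$ of a site of $\mathcal O\cap\Lambda_{7L}$, and all its vertices are $s$-long. By chaining, all $L$-long vertices of $\Lambda_{5L}$ are connected in $\Lambda_{10L}$. Finally, $\mathcal O$ has a site in $\Lambda_{L/2}$ and a site in $\Lambda_{5L}\setminus\Lambda_{4L}$. Chaining between them produces an $L$-long vertex in $\Lambda_L$. Thus $\cG(L)$ occurs.
\end{proof}

\section{Proof of the corollaries}

The events $U(L)$ can also be chained. If $|x-x'|\leq L$, then a crossing of $\Lambda_{8L}(x)\setminus\Lambda_L(x)$ contains a crossing of $\Lambda_{4L}(x')\setminus\Lambda_{2L}(x')$. By the Markov property and \cite{LSS97}, there is therefore $\eta'>0$ with the following property. Suppose that $U(L)$ has probability at least $1-\eta'$ under all boundary conditions, or under all boundary sources. Then the points of $L\Z^2\times\{0\}^{d-2}$ at which its translate occurs dominate a supercritical site percolation, and paths of such points induce open paths.

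\begin{proof}[Proof of Corollary~\textup{\ref{cor:slab}}]
The first bound follows from Theorem~\ref{thm:main}, since $\phi^\xi_{\Lambda_{10L}}$ is a mixture of measures in $\cM^{\rm RC}(\Lambda_{10L})$. Now take $\beta=\beta_c+N^{-1/(2\kappa)}$ and $L=\lfloor N/10\rfloor$. Then $\eps^\kappa L\to\infty$, so for $N$ large the observation above shows that the FK model on the slab percolates. Hence $\beta_c(N)\leq\beta$. The inequality $\beta_c(N)\geq\beta_c$ follows from Griffiths' inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:lower}}]
For $c$ small, the assumption $1\leq L\leq c\eps^{-1/d}$ forces $\eps=\beta-\beta_c$ to be small. Set $\beta'=\beta_c-\eps$. For each current, an edge has total weight $1$, $\sinh\beta$ or $\cosh\beta-1$ according to whether its value is zero, odd, or positive and even. Replacing $\beta$ by $\beta'$ therefore changes the probability of $U(L)^c$ by a factor at most $\exp(C\eps L^d)\leq2$.

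If the proposition failed for some $c\leq\eta'/2$ this small, then $U(L)$ would have probability at least $1-\eta'$ at $\beta'$, for all boundary sources. Under $\bP^{\emptyset,\emptyset}_{\Lambda_N}$ at $\beta'$, the box $\Lambda_{2L}$ would then be connected to distance $N/2$ with probability bounded below uniformly in $N$. This is impossible: by \eqref{eq:switch}, $\bP^{\emptyset,\emptyset}_{\Lambda_N}[x\lr y]=\langle\sigma_x\sigma_y\rangle_{\Lambda_N,\beta'}^2$, which decays exponentially \cite{ABF87}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:trunc}}]
The lower bound is Griffiths' inequality. For the upper bound, we may assume that $A$ and $B$ are even. Indeed, the plus state is mixing and $m(\beta)>0$, so adding a far away point to $A$ or to $B$ changes neither side in the limit. Take $\kappa\geq\kappa_0+1$, and let $r_b$ be the largest power of two not exceeding $\dist(b,A)$. We may assume that $\eps^\kappa\dist(b,A)\geq1$ for all $b\in B$, since the bound is trivial otherwise. Then $\eps^{\kappa_0}r_b\geq\eps^\kappa\dist(b,A)\geq1$.

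Let $R$ be a large power of two, and let $G$ be obtained from $\Z^d$ by contracting the complement of $\Lambda_{20R}$ to a vertex. By \eqref{eq:switch},
\[
1-\frac{\langle\sigma_A\rangle_G\langle\sigma_B\rangle_G}{\langle\sigma_A\sigma_B\rangle_G}=\bP_G^{A\cup B,\emptyset}[\mathcal F_B^c].
\]
On $\mathcal F_B^c$, two distinct clusters contain an odd number of points of $B$. Each contains an even number of points of $A\cup B$, so both meet $A$. There are thus $b,b'\in B$, not connected to each other, which are $r_b$-long and $r_{b'}$-long respectively.

If $\cG_b(r)$ holds for all powers of two $r\in[r_b,R]$, then by induction on $r$ the vertex $b$ is connected to an $R$-long vertex of $\Lambda_R(b)$. The same applies to $b'$, and on $\cG(R)$ these two $R$-long vertices are connected. So one of these events fails. By \eqref{eq:RCdone} and the Markov property,
\[
\bP_G^{A\cup B,\emptyset}[\mathcal F_B^c]\leq\exp(-\eps^{\kappa_0}R)+\sum_{b\in B}\sum_{j\geq0}\exp(-\eps^{\kappa_0}2^jr_b).
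\]
The inner sum is at most $2\exp(-\eps^\kappa\dist(b,A))$. Letting $R\to\infty$ completes the proof.
\end{proof}

\end{document}
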